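\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{ass}{Assumption}[section]
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{rems*}{Remarks}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\GG{\mathbb G}
\def\e{\mathrm e}
\def\di{\mathrm d}
\def\MA{\mathrm{MA}}
\newcommand{\mc}[1]{\mathcal{#1}}

\begin{document}
\title[Mott's law for a random Schr\"odinger operator]{Mott's Law for a Random Schr\"odinger Operator Weakly Coupled to a Heat Bath}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mott's law of variable range hopping, $-\log\sigma\asymp T^{-1/(d+1)}$, is obtained for the dc conductivity of fermions on a cubic lattice of dimension $d\ge2$, subject to a large static random potential and to thermal noise in the weak coupling limit. The transition rates are the golden rule rates between the true eigenfunctions of the Anderson model. The Mott temperature is determined exactly for the Miller--Abrahams network built from these rates, and within a factor of two for the full master equation with Pauli exclusion. A main step is to show that localized eigenfunctions decay at a definite, direction dependent, exponential rate.
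\end{abstract}
\maketitle

\section{Introduction}
An Anderson insulator conducts only with the help of its environment. At low temperature $T$, in dimension $d\ge 2$, its conductivity is expected to follow Mott's law \cite{Mott},
\[
\sigma(T)\ \approx\ \exp\big[-(T_0/T)^{\frac1{d+1}}\big].
\]
The law is a basic part of the physics of disordered solids \cite{SE}, but to our knowledge it has not been derived from a random Schr\"odinger operator. The heuristic argument is short. A thermally assisted hop over a distance $r$ has a tunneling factor $\e^{-2r/\xi}$, with $\xi$ the localization length. If $n$ is the density of states, the best target within that distance lies about $1/(nr^d)$ from the Fermi energy. Minimizing $2r/\xi+1/(nr^dT)$ gives the exponent $1/(d+1)$. Ambegaokar, Halperin and Langer \cite{AHL} refined this by a percolation argument for the resistor network of Miller and Abrahams \cite{MA}, which also predicts $T_0$.

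The mathematical work on this subject begins after the Schr\"odinger operator has been removed. One postulates a point process of localization centers, independent energies, and a tunneling factor exactly equal to $\e^{-2r/\xi}$. For such models Mott's law was proved as a lower bound by Faggionato, Schulz-Baldes and Spehner \cite{FSS} and as an upper bound by Faggionato and Mathieu \cite{FM}. The percolation constant was identified by Faggionato \cite{Fa}; see also \cite{FH}. For the Anderson model itself, Klein, Lenoble and M\"uller \cite{KLM} proved an upper bound related to a different formula of Mott, on the ac conductivity without a bath.

One obstacle to starting from the Hamiltonian is that the theory of localization bounds eigenfunctions from \emph{above}, while transport requires bounds from \emph{below}. To find $T_0$, the two must match. Inside the spectrum the tail of an eigenfunction is a sum over paths with competing signs, and on a lattice of dimension $d\ge2$ no deterministic principle prevents it from vanishing. Moreover, energies, centers and tails are all functions of the same potential, with correlations of unbounded range.

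Transport induced by noise in a localized system was established by Schenker \cite{Sc}. For the Anderson model perturbed by a Markov potential of strength $g$, he proved diffusion with a constant $D=Fg^2+o(g^2)$, where $0<F<\infty$; see also \cite{FS}. Noise of that kind acts as a bath at infinite temperature. Our purpose is to find out how transport at order $g^2$ behaves when the bath is cold.

To be specific, let
\begin{equation}\label{eq:H}
H\psi(x)\ =\ \sum_{y\sim x}\psi(y)+V_x\psi(x),\qquad V_x=\lambda\omega_x,
\end{equation}
where $y\sim x$ denotes nearest neighbors in $\Z^d$ and the $\omega_x$ are independent with a common bounded density supported in $[-1,1]$. Let $\phi_i$ and $E_i$ be the real normalized eigenfunctions and the eigenvalues of $H$ restricted to $\Lambda_L=\{1,\dots,L\}^d$. Fill the sample with spinless fermions and couple the density at each site, with strength $g$, to its own phonon bath at temperature $T=1/\beta$. Attach leads $a=0,1$, with chemical potentials $\mu_a$, to the faces $\{x^{(1)}=1\}$ and $\{x^{(1)}=L\}$.

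In the weak coupling limit \cite{Da}, on the time scale $g^{-2}$, the occupation numbers $\eta_i\in\{0,1\}$ of the eigenfunctions form a Markov chain with golden rule rates. We take this chain as the definition of the model.
\begin{enumerate}
\item A particle in state $i$ jumps to an empty state $j$ at rate
\begin{equation}\label{eq:rates}
w_{ij}=\Gamma_\beta(E_i-E_j)\,O_{ij},\qquad O_{ij}=\sum_x\phi_i(x)^2\phi_j(x)^2 .
\end{equation}
In this introduction $\Gamma_\beta(\nu)=\nu^3\e^{-|\nu|}/(1-\e^{-\beta\nu})$.
\item Lead $a$ fills an empty state $i$ at rate $t_i^af(E_i-\mu_a)$ and empties an occupied one at rate $t_i^a(1-f(E_i-\mu_a))$. Here $f(u)=(1+\e^{\beta u})^{-1}$, and $t_i^a$ is the sum of $\phi_i(x)^2$ over the corresponding face.
\end{enumerate}
If $\mc J$ is the stationary current from lead $1$ to lead $0$, the \emph{conductivity} at Fermi energy $\mu$ is
\[
\sigma_L\ :=\ L^{2-d}\,\frac{\partial\mc J}{\partial\mu_1}\Big|_{\mu_0=\mu_1=\mu}.
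\]
The physics literature usually closes the equations for the mean occupation numbers by neglecting correlations. The result is the conductivity $\sigma_L^{\MA}$ of the Miller--Abrahams network, defined in \S\ref{sec:cond}. We treat both quantities. Let $n(\mu)$ be the derivative of the integrated density of states.

\begin{thm}[Mott's law]\label{thm:mott}
Let $d\ge2$ and let $\lambda$ be sufficiently large. For almost every $\mu$ with $n(\mu)>0$ there is $T_0\in(0,\infty)$ with the following property. For each $\epsilon>0$ and each sufficiently small $T$, with probability one,
\begin{equation}\label{eq:mott}
\exp\Big[-(1+\epsilon)\Big(\frac{2T_0}{T}\Big)^{\frac1{d+1}}\Big]\ \le\ \sigma_L\ \le\ \exp\Big[-(1-\epsilon)\Big(\frac{T_0}{T}\Big)^{\frac1{d+1}}\Big]
\end{equation}
and
\begin{equation}\label{eq:mottMA}
\exp\Big[-(1+\epsilon)\Big(\frac{T_0}{T}\Big)^{\frac1{d+1}}\Big]\ \le\ \sigma_L^{\MA}\ \le\ \exp\Big[-(1-\epsilon)\Big(\frac{T_0}{T}\Big)^{\frac1{d+1}}\Big]
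\end{equation}
for all large $L$.
\end{thm}

\begin{rems*}
a) We will find $T_0=\zeta_c^{d+1}/n(\mu)$, where $\zeta_c$ is the percolation threshold of \cite{AHL} with $r/\xi$ replaced by a norm $\gamma_\mu$ on $\R^d$. This norm is the exact rate of decay of the Green function and of the eigenfunctions near $\mu$. Its existence is part of the result (Theorem \ref{thm:norm} and Lemma \ref{lem:local}).
b) The constant $T_0$ does not depend on the spectral function of the bath.
c) The order of limits is $g\to0$, then $L\to\infty$, then $T\to0$. In contrast with \cite{Sc}, no statement is made about the coupled system at fixed $g$.
\end{rems*}

The remaining sections are arranged as follows.
\begin{enumerate}
\item In \S\ref{sec:results} we give the general assumptions and state the results that imply Theorem \ref{thm:mott}.
\item In \S\ref{sec:eigen} we construct the norm and describe the eigenfunctions near the Fermi energy.
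\item The bounds on the conductivity are proved in \S\ref{sec:proof}.
\item Two appendices treat Pauli exclusion and a percolation estimate.
\end{enumerate}

We end the introduction with a question that is left open. The factor $2$ in eq.\ \eqref{eq:mott} arises because our lower bound uses only states above $\mu$. A hop across the Fermi energy creates a particle and a hole, and the next hop takes place in the presence of both. The network neglects such correlations, whose relevance was noted in \cite{Ri}. We expect them to change the constant.

\begin{conj}
There is $T_*\in(T_0,2T_0)$ such that $\sigma_L$ satisfies eq.\ \eqref{eq:mottMA} with $T_*$ in place of $T_0$.
\end{conj}

\section{General results}\label{sec:results}
Throughout, $d\ge2$ and $|x|$ is the maximum norm. We write $B_r(x)=\{y\in\Z^d:|y-x|\le r\}$ and $B_r=B_r(0)$. The restriction of $H$ to $\ell^2(\Lambda)$ is $H_\Lambda$, and $G_\Lambda(x,y;z)$ is the kernel of $(H_\Lambda-z)^{-1}$. Positive constants $C,c$ may change from line to line. They never depend on $\beta$ or $L$.

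\subsection{Assumptions}
\begin{ass}[Potential]\label{ass:V}
The $V_x$ in eq.\ \eqref{eq:H} are independent, with a common density $\varrho$ that is bounded and compactly supported.
\end{ass}

\begin{ass}[Localization]\label{ass:loc}
There are $s\in(0,1)$ and $A,m>0$ such that
\begin{equation}\label{eq:FM}
\E|G_\Lambda(x,y;z)|^s\ \le\ A\e^{-m|x-y|}
\end{equation}
for all $\Lambda\subset\Z^d$, $x,y\in\Lambda$ and $z\notin\R$.
\end{ass}
This holds for large $\lambda$ \cite{AM}. For finite $\Lambda$ it extends to real $z$ by Fatou's lemma.

\begin{ass}[Bath]\label{ass:bath}
The function $\Gamma_\beta\ge0$ satisfies $\Gamma_\beta(-\nu)=\e^{-\beta\nu}\Gamma_\beta(\nu)$. There are $\kappa,\nu_0>0$ such that, uniformly in $\beta\ge1$, we have $\Gamma_\beta(\nu)\le C$ for $\nu>0$ and $\Gamma_\beta(\nu)\ge c\nu^\kappa$ for $0<\nu\le\nu_0$.
\end{ass}

\subsection{Conductances}\label{sec:cond}
Let $f_i=f(E_i-\mu)$ and
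\[
c_{ij}=w_{ij}f_i(1-f_j)=c_{ji},\qquad c_i^a=t_i^af_i(1-f_i).
\]
The Miller--Abrahams network has conductance
\begin{equation}\label{eq:CMA}
\mc C_L^{\MA}\ :=\ \min_{\Phi}\Big\{\sum_{\{i,j\}}c_{ij}(\Phi_i-\Phi_j)^2+\sum_{i}\sum_{a=0,1}c_i^a(\Phi_i-a)^2\Big\},
\end{equation}
and $\sigma_L^{\MA}:=\beta L^{2-d}\mc C_L^{\MA}$. Define $\mc C_L^+$ in the same way, keeping only the states with $E_i\ge\mu$. The following deterministic comparison is proved in Appendix \ref{app:excl}.

\begin{prop}\label{prop:excl}
$\ \frac1{81}\,\beta L^{2-d}\,\mc C_L^+\ \le\ \sigma_L\ \le\ \sigma_L^{\MA}$.
\end{prop}

It is convenient to introduce
\[
\xi_{ij}\ :=\ -\log O_{ij}+\tfrac\beta2\big(|E_i-\mu|+|E_j-\mu|+|E_i-E_j|\big).
\]
For $E_i>E_j$ the second term equals $\beta(E_i-\mu)_++\beta(\mu-E_j)_+$. Since $\frac12\le f(u)\e^{\beta u_+}\le1$, Assumption \ref{ass:bath} gives
\begin{equation}\label{eq:cij}
c\,|E_i-E_j|^\kappa\,\e^{-\xi_{ij}}\ \le\ c_{ij}\ \le\ C\e^{-\xi_{ij}},
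\end{equation}
where the lower bound requires $|E_i-E_j|\le\nu_0$. Note also that $\sum_jO_{ij}=1$.

Let $u_k$ be the norm of $\phi_i$ on the layer $\{x^{(1)}=k\}$, with $u_0=0$. The eigenvalue equation gives $u_{k+1}\le Cu_k+u_{k-1}$. Therefore
\begin{equation}\label{eq:contact}
\sum_{x^{(1)}\le k}\phi_i(x)^2\ \le\ C^k\,t_i^0,
\end{equation}
and likewise at the other face. In particular $t_i^a>0$, so the Markov chain is irreducible.

\subsection{Theorems}
For fixed real $E$, the limit $G(x,y;E)=\lim_{r\to\infty}G_{B_r}(x,y;E)$ exists almost surely; see eq.\ \eqref{eq:Gconv} below.

\begin{thm}[Exact rate of decay]\label{thm:norm}
For each $E\in\R$ there is a non-random norm $\gamma_E$ on $\R^d$, invariant under reflections and permutations of the coordinates, such that
\begin{equation}\label{eq:shape}
\lim_{R\to\infty}\ \frac1R\ \E\max_{y\in B_R}\Big|\log|G(0,y;E)|+\gamma_E(y)\Big|\ =\ 0 .
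\end{equation}
\end{thm}

For a random walk killed by a non-negative potential, where all paths contribute with the same sign, such norms were constructed by Zerner \cite{Ze}. Here $E$ may lie inside the spectrum.

\begin{defn}\label{def:reg}
An energy $\mu$ is \emph{regular} if $n(\mu)$ exists and is positive, and $\mu$ is a point of density of a measurable set $\mc E\ni\mu$ on which $E\mapsto\gamma_E$ is continuous and the convergence in eq.\ \eqref{eq:shape} is uniform.
\end{defn}
Here norms are compared uniformly on the unit sphere. By the theorems of Lusin, Egorov and Lebesgue, almost every $\mu$ with $n(\mu)>0$ is regular.

Fix a regular $\mu$ and write $\gamma=\gamma_\mu$. On $\R^d\times\R$ define
\[
\Xi\big((y,\varepsilon),(y',\varepsilon')\big)\ :=\ 2\gamma(y-y')+\tfrac12\big(|\varepsilon|+|\varepsilon'|+|\varepsilon-\varepsilon'|\big).
\]
Take a Poisson process of unit intensity on $\R^d\times\R$ and join two points when $\Xi\le\zeta$. Let $\zeta_c$ be the infimum of the $\zeta$ for which an infinite component exists with positive probability. Let $\zeta_c^+$ be the same threshold for the points with $\varepsilon\ge0$. Then
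\begin{equation}\label{eq:thresholds}
0\ <\ \zeta_c\ \le\ \zeta_c^+\ \le\ 2^{\frac1{d+1}}\zeta_c\ <\ \infty .
\end{equation}
Positivity and finiteness follow by comparison with the Boolean model of fixed radius. Since $\Xi$ is homogeneous of degree one, the threshold at intensity $t$ is $t^{-1/(d+1)}$ times the threshold at intensity one. The map $\varepsilon\mapsto|\varepsilon|$ does not increase $\Xi$ and produces intensity $2$ on the half space. This gives the upper bound on $\zeta_c^+$.

The \emph{Mott length} is
\[
\ell\ :=\ \big(\beta/n(\mu)\big)^{\frac1{d+1}} .
\]

\begin{thm}\label{thm:main}
Let $\mu$ be regular and $\epsilon>0$. For each sufficiently large $\beta$, almost surely,
\begin{gather}
\limsup_{L\to\infty}L^{2-d}\mc C_L^{\MA}\ \le\ \e^{-(\zeta_c-\epsilon)\ell},\label{eq:upper}\\
\liminf_{L\to\infty}L^{2-d}\mc C_L^{\MA}\ \ge\ \e^{-(\zeta_c+\epsilon)\ell},\qquad
\liminf_{L\to\infty}L^{2-d}\mc C_L^{+}\ \ge\ \e^{-(\zeta_c^++\epsilon)\ell}.\label{eq:lower}
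\end{gather}
\end{thm}

With $T_0=\zeta_c^{d+1}/n(\mu)$ we have $\zeta_c\ell=(T_0/T)^{1/(d+1)}$. Thus Theorem \ref{thm:mott} follows from Theorem \ref{thm:main}, Proposition \ref{prop:excl} and eq.\ \eqref{eq:thresholds}. It holds for every model satisfying Assumptions \ref{ass:V}--\ref{ass:bath}.

\section{Eigenfunction analysis}\label{sec:eigen}
\subsection{Known estimates}
In this section $\Lambda$ is finite or equal to $\Z^d$. A \emph{state of} $\Lambda$ is a real normalized eigenfunction of $H_\Lambda$, up to sign, extended by zero. Its \emph{mass} in a set is the sum of its squares over that set. We use four standard consequences of Assumptions \ref{ass:V} and \ref{ass:loc}.
\begin{enumerate}
\item[(K1)] \emph{Localization} \cite[Ch.\ 7]{AW}, \cite{KM}. Almost surely $H_\Lambda$ has simple pure point spectrum. The correlator $Q_\Lambda(x,y)=\sum_i|\phi_i(x)\phi_i(y)|\le1$ satisfies $\E Q_\Lambda(x,y)\le C\e^{-c|x-y|}$, uniformly in $\Lambda$.
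\item[(K2)] \emph{Spectral averaging} \cite{SW}. If $\Lambda$ is finite and $h(E,V)\ge0$ does not depend on $V_x$, then
\[
\E\sum_i\phi_i(x)^2h(E_i,V)\ \le\ \|\varrho\|_\infty\int\E\,h(E,V)\,\di E .
\]
\item[(K3)] \emph{Minami's estimate} \cite{Mi,CGK}. The probability that two eigenvalues of $H_\Lambda$ lie within $t$ of each other is at most $C|\Lambda|^2t$. This remains true if some hopping terms are deleted.
\item[(K4)] \emph{Poisson statistics} \cite{Mi}. If $n(\mu)$ exists and is positive, then along growing cubes $\Lambda$ the points $|\Lambda|(E_i-\mu)$ converge in law to a Poisson process of intensity $n(\mu)$.
\end{enumerate}

The \emph{center} $x_i$ of a state is the lexicographically first maximizer of $|\phi_i|$. Since $|\phi_i(y)|\le|\phi_i(x_i)|$,
\begin{equation}\label{eq:center}
\sum_{i:\,x_i=x}\phi_i(y)^2\ \le\ Q_\Lambda(x,y).
\end{equation}
Let $N_x$ be the number of states centered at $x$, and let $\|\cdot\|_q$ be the norm of $L^q(\P)$. By eq.\ \eqref{eq:center}, (K1) and $Q_\Lambda\le1$,
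\begin{equation}\label{eq:moments}
\|N_x\|_4\le C,\qquad\Big\|\sum_{x_i=x,\ x_j=y}O_{ij}\Big\|_2\ \le\ \sum_u\|Q_\Lambda(x,u)\|_4\|Q_\Lambda(y,u)\|_4\ \le\ C\e^{-c|x-y|}.
\end{equation}

We say that $\Lambda$ is \emph{$t$-localized on} $B$ if $Q_\Lambda(x,y)\le\e^{-c_0|x-y|}$ whenever $x\in B$ and $|x-y|\ge t$. We fix $c_0>0$ so small that, by (K1), this fails with probability at most $C|B|\e^{-ct}$. When it holds, a state centered in $B$ has mass at most $C\e^{-ct'}$ at distance $t'$ or more from its center, for every $t'\ge t$.

\subsection{Proof of Theorem \ref{thm:norm}}
We drop $E$ from the notation. For finite sets $B_r(x)\subset\Lambda\subset\Lambda'$ and $y\in\Lambda$,
\[
G_{\Lambda'}(x,y)-G_\Lambda(x,y)\ =\ -\sum_{u\in\Lambda,\ u'\in\Lambda'\setminus\Lambda,\ u\sim u'}G_\Lambda(x,u)G_{\Lambda'}(u',y).
\]
By eq.\ \eqref{eq:FM} and Cauchy--Schwarz, the limit $G$ exists, is translation covariant, obeys eq.\ \eqref{eq:FM}, and satisfies
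\begin{equation}\label{eq:Gconv}
\E|G_\Lambda(x,y)-G(x,y)|^{s/2}\ \le\ C\e^{-cr}\qquad\text{if }B_r(x)\subset\Lambda,\ y\in\Lambda .
\end{equation}

The key observation is that the randomness at a single site suffices to prevent cancellation between the paths that visit the site and those that avoid it.

\begin{lem}\label{lem:triangle}
Let $t>0$. If $y\notin\{x,z\}$, then
\begin{equation}\label{eq:triangle}
\P\big(|G(x,z)|<t\,|G(x,y)G(y,z)|\big)\ \le\ 8\|\varrho\|_\infty t .
\end{equation}
If $y=x$ or $y\sim x$, then $\P(|G(x,y)|<t)\le Ct^c$.
\end{lem}

\begin{proof}
Both events are defined by strict inequalities, so it suffices to prove the bounds for $G_\Lambda$, uniformly in large finite $\Lambda$.

By the Schur formula, $w=1/G_\Lambda(y,y)$ equals $V_y$ plus a quantity independent of $V_y$. Furthermore $G_\Lambda(x,y)=\alpha/w$ and $G_\Lambda(y,z)=\alpha'/w$ with $\alpha,\alpha'$ independent of $V_y$, and
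\[
G_\Lambda(x,z)=G_{\Lambda\setminus\{y\}}(x,z)+\alpha\alpha'/w .
\]
If $\alpha\alpha'=0$ the event is empty. Otherwise it reads $|w(1+\theta w)|<t$, with $\theta$ independent of $V_y$. Either $|1+\theta w|\ge\frac12$, and then $|w|<2t$, or $|\theta w|>\frac12$, and then $|w+1/\theta|<2t$. Integrating over $V_y$ gives eq.\ \eqref{eq:triangle}.

For the second claim, let $S$ consist of $x$ and its neighbors. The $S\times S$ block of $G_\Lambda$ is $(V_S+M)^{-1}$, where the matrix $M$ is independent of the potential $V_S$ on $S$. The entries of $M$ have bounded $s$-th moments, by eq.\ \eqref{eq:FM} for $\Lambda\setminus S$. As $x$ has no neighbor outside $S$, we have $M(x,y)=1$ for $y\sim x$. Cramer's rule gives
\[
|G_\Lambda(x,y)|=|P|/|\det(V_S+M)| .
\]
Here $P$ is affine in each of the variables $V_u$, $u\in S\setminus\{x,y\}$, and the coefficient of their product is $\pm1$. Applying $\E|\alpha V_u+\alpha'|^{-1/2}\le C|\alpha|^{-1/2}$ to one variable at a time, we get $\E|P|^{-1/2}\le C$. The determinant has a bounded moment of order $s/|S|$, and the claim follows.
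\end{proof}

By the lemma and induction along lattice paths, $G(x,y)\ne0$ almost surely. Put
\[
a(x,y)=-\log|G(x,y)|,\qquad \mathsf e(x,y,z)=\big(a(x,z)-a(x,y)-a(y,z)\big)_+ .
\]
The variables $\mathsf e(x,y,z)$ have uniform exponential tails. This follows from eq.\ \eqref{eq:triangle}, or from eq.\ \eqref{eq:FM} if $y\in\{x,z\}$. The negative part of $a(x,y)$ also has a uniform exponential tail, by eq.\ \eqref{eq:FM}. Adding along a lattice path, we obtain
\begin{equation}\label{eq:aq}
\|a(x,y)\|_q\ \le\ C_q(1+|x-y|)\qquad\text{for all }q<\infty .
\end{equation}

Let $C_0=\sup\E\,\mathsf e$. The function $x\mapsto\E a(0,x)+C_0$ is subadditive, so
\[
\gamma(x):=\lim_{j\to\infty}\tfrac1j\E a(0,jx)
\]
exists for $x\in\Z^d$. It is subadditive, homogeneous and invariant under the lattice symmetries. Eq.\ \eqref{eq:FM} and Jensen's inequality give $\gamma(x)\ge m|x|/s$. Hence $\gamma$ extends to a norm on $\R^d$.

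Next we show that
\begin{equation}\label{eq:radial}
\tfrac1j\,a(0,jx)\to\gamma(x)\qquad\text{in }L^1(\P).
\end{equation}
Let $x\neq0$, fix $k$, and put $J=\lfloor j/k\rfloor$. Then $a(0,jx)$ is at most
\[
\sum_{l=0}^{J-1}a\big(lkx,(l+1)kx\big)+a(Jkx,jx)
\]
plus $J$ terms $\mathsf e$. By the ergodic theorem,
\[
\limsup_{j\to\infty}\E\big(\tfrac1ja(0,jx)-\gamma(x)\big)_+\ \le\ \big|\tfrac1k\E a(0,kx)-\gamma(x)\big|+C_0/k .
\]
The right side vanishes as $k\to\infty$. Since the means converge, eq.\ \eqref{eq:radial} follows.

It remains to make the convergence uniform. Given $\delta\in(0,1)$, choose $K$ with $2^K\le\delta R<2^{K+1}$. Let $\pi_ky=2^k\lfloor2^{-k}y\rfloor$, coordinatewise. Let $\mathsf e^*$ be the maximum of $\mathsf e$ over triples in $B_{2R}$, so that $\E\mathsf e^*\le C\log R$. By symmetry of $a$,
\[
|a(0,y)-a(0,\pi_Ky)|\ \le\ \sum_{k<K}\big(|a(\pi_ky,\pi_{k+1}y)|+\mathsf e^*\big).
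\]
As $y$ ranges over $B_R$, the pair $(\pi_ky,\pi_{k+1}y)$ takes at most $C(R/2^k)^d$ values. By eq.\ \eqref{eq:aq} with $q=2d$, the expected maximum of $|a|$ over these pairs is at most $C(R2^k)^{1/2}$. Thus
\[
\E\max_{y\in B_R}|a(0,y)-a(0,\pi_Ky)|\ \le\ C\sqrt\delta\,R+C\log^2R .
\]
Also $|\gamma(y)-\gamma(\pi_Ky)|\le C\delta R$. Finally $\pi_Ky=2^Kx$ with $x$ in a finite set that depends only on $\delta$. Apply eq.\ \eqref{eq:radial} to these $x$, let $R\to\infty$, and then let $\delta\to0$. \qed

\subsection{Change of volume}
The next lemma is of a familiar type; compare \cite{GK}.

\begin{lem}\label{lem:match}
Let $\Lambda,\Lambda'\supset B_{4r}(x)$. Outside an event of probability $C\e^{-c\sqrt r}$, each state $\phi_i$ of $\Lambda$ centered in $B_r(x)$ has a \emph{partner} $\phi_{i'}$ among the states of $\Lambda'$, such that for a suitable choice of sign
\[
\|\phi_i-\phi_{i'}\|+|E_i-E_{i'}|\le\e^{-cr},\qquad|x_i-x_{i'}|\le2\sqrt r .
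\]
Distinct states have distinct partners, and $|O_{ij}-O_{i'j'}|\le4\e^{-cr}$.
\end{lem}

\begin{proof}
We may take $x=0$ and $r$ large. Let $B=B_{4r}$. By (K1) and (K3) we may suppose that $\Lambda$ and $\Lambda'$ are $\sqrt r$-localized on $B$ and that the eigenvalues of $H_B$ are $\e^{-\sqrt r}$ apart. If $\phi$ is a state of $\Lambda$ or $\Lambda'$ centered in $B_{3r}$, with energy $E$, then $\|(H_B-E)1_B\phi\|\le\e^{-cr}$. By the spectral theorem, $\phi$ is within $\e^{-cr}$ of a state of $B$, both in norm and in energy.

Let $\phi_i$ be centered in $B_r$. Its mass outside $B_{2r}$ is at most $\e^{-cr}$. By eq.\ \eqref{eq:center}, the states of $\Lambda'$ centered outside $B_{3r}$ have total mass at most $\e^{-cr}$ in $B_{2r}$. At most $2|B|$ states of $\Lambda'$ are centered in $B_{3r}$, since each has at least half its mass in $B$. By Parseval's identity one of the latter, $\phi_{i'}$, satisfies $|\langle\phi_i,\phi_{i'}\rangle|\ge c|B|^{-1/2}$. So $\phi_i$ and $\phi_{i'}$ are close to the \emph{same} state of $B$, and hence to each other.

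Each of the two has nearly all its mass within $\sqrt r$ of its center, which bounds $|x_i-x_{i'}|$. The last two claims follow from orthogonality and from $\sum_y|\phi_i(y)^2-\phi_{i'}(y)^2|\le2\|\phi_i-\phi_{i'}\|$.
\end{proof}

\subsection{States near the Fermi energy}
From now on $\mu$ is regular and $\gamma=\gamma_\mu$. Define the rescaled energy and the windows
\[
\varepsilon(E)=\beta(E-\mu)/\ell=n(\mu)\ell^d(E-\mu),\qquad I_M=\{E:|\varepsilon(E)|\le M\}.
\]
Given $\delta\in(0,1)$, let $b=\lfloor\delta\ell\rfloor$ and tile $\Z^d$ by the \emph{cells} $\Delta_z=bz+\{0,\dots,b-1\}^d$, $z\in\Z^d$.

\begin{lem}\label{lem:local}
Fix $\delta\in(0,1)$, $M\ge1$ and a sufficiently large $K\ge 8M$. Let $B=B_{K\ell}$. With probability tending to one as $\ell\to\infty$, the following hold.
\begin{enumerate}
\item[(a)] $B$ is $\sqrt\ell$-localized on $B$. The eigenvalues of $H_B$ are $\ell^{-3d}$ apart, and so are those of $\bigoplus_{\Delta_z\subset B}H_{\Delta_z}$.
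\item[(b)] Let $\Delta_z\subset B_{M\ell}$. If a state of $B$ is centered in $\Delta_z$ and its energy lies in $I_M$, then that energy is within $\ell^{-4d}$ of an eigenvalue of $H_{\Delta_z}$. Conversely, each eigenvalue of $H_{\Delta_z}$ in $I_M$ is within $\ell^{-4d}$ of the energy of a state of $B$ centered in $\Delta_z$.
\item[(c)] Each state $\phi_i$ of $B$ with $E_i\in I_M$ and $x_i\in B_{M\ell}$ satisfies
\[
\big|\log|\phi_i(y)|+\gamma(y-x_i)\big|\ \le\ \delta\ell\qquad\text{for all }y\in B_{M\ell}(x_i).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) follows from (K1) and (K3). In the same way we may assume that each cell in $B$ is $\sqrt\ell$-localized on itself.

For (b), let $r=\sqrt\ell$. There are $O(\ell^{d-1/2})$ sites of $B$ within $6r$ of the boundary of a cell. Consider the states, of $B$ or of a cell in $B$, with energy in $I_M$. By (K2) their expected total mass on these sites is $O(\ell^{-1/2})$. So with high probability none of them is centered within $5r$ of a cell boundary. Now apply Lemma \ref{lem:match} at each remaining site of $\Delta_z$, to the pair $B,\Delta_z$ in both orders.

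For (c), let $x\in B$ and suppose $E$ is not an eigenvalue of $H_{B\setminus\{x\}}$. There is a unique $\psi_{x,E}$ with $\psi_{x,E}(x)=1$ that solves $(H_B-E)\psi=0$ on $B\setminus\{x\}$. It does not depend on $V_x$. It equals $G_B(x,\cdot\,;E)/G_B(x,x;E)$ if $E$ is not an eigenvalue of $H_B$, and it equals $\phi_i/\phi_i(x)$ if $E=E_i$ and $\phi_i(x)\ne0$. Call $(x,E)$ \emph{typical} if $\psi_{x,E}$ is defined and
\[
\big|\log|\psi_{x,E}(y)|+\gamma(y-x)\big|\le\delta\ell/4\qquad\text{for all }y\in B_{2M\ell}(x).
\]

Let $x\in B_{2M\ell}$ and $E\in I_M\cap\mc E$. By Definition \ref{def:reg}, with probability $1-o(1)$,
\[
\log|G(x,y;E)|=-\gamma(y-x)+o(\ell)\qquad\text{for all }y\in B_{2M\ell}(x).
\]
By eq.\ \eqref{eq:Gconv}, with probability $1-o(1)$ all these matrix elements differ from those of $G_B$ by at most $\e^{-cK\ell}$, where $c$ does not depend on $K$. For large $K$ it follows that $(x,E)$ is typical with probability $1-o(1)$, uniformly in such $x$ and $E$. Since $|I_M|=O(\ell^{-d})$ and $|I_M\setminus\mc E|=o(\ell^{-d})$, (K2) gives
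\[
\E\sum_{x\in B_{2M\ell}}\ \sum_{E_i\in I_M}\phi_i(x)^2\,1\big[(x,E_i)\text{ is not typical}\big]\ =\ o(1).
\]
So with high probability the double sum is less than $\frac12$. By (a), each state in (c) then has a site $x\in B_{\sqrt\ell}(x_i)$ with $\phi_i(x)\ne0$ and $(x,E_i)$ typical. Subtract the typical estimate at $x_i$ from the one at $y$, and use $|B|^{-1/2}\le|\phi_i(x_i)|\le1$. This proves (c).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\subsection{A lattice percolation model}\label{sec:lattice}
In this section $C_*$ denotes constants that depend only on $\gamma$. Given $\zeta>0$ and a small $\delta$, let $\GG_\zeta$ be the graph with vertices $v=(z,k)\in\Z^d\times\Z$, $\delta|k|\le\zeta$, in which $v\ne w$ are adjacent when $\Xi(\delta v,\delta w)\le\zeta$. Let $\GG_\zeta^+$ be the subgraph with $k\ge0$. Both graphs have edges of bounded length and are invariant under the symmetries of $\Z^d$ acting on $z$. The vertex $(z,0)$ is adjacent to $(z,k)$ for every $k\ne0$, and to $(z',0)$ for $z'\sim z$. Hence the part of either graph over any box is connected.

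Put $p=1-\e^{-\delta^{d+1}}$, and let $p_c$ denote the threshold for site percolation. For small $\delta$,
\begin{equation}\label{eq:pc}
p<p_c(\GG_\zeta)\ \text{ if }\zeta<\zeta_c,\qquad p>p_c(\GG_\zeta)\ \text{ if }\zeta>\zeta_c,
\end{equation}
and likewise for $\GG_\zeta^+$ and $\zeta_c^+$. To see this, take a Poisson process of intensity $t$ and declare $v$ open if $\delta v+[0,\delta)^{d+1}$ contains a point. This is site percolation with parameter $1-\e^{-t\delta^{d+1}}$, and the rounding changes $\Xi$ by at most $C_*\delta$. In the first case choose $t>1$ with $t^{1/(d+1)}(\zeta+C_*\delta)<\zeta_c$. In the second choose $t<1$ with $t^{1/(d+1)}(\zeta-C_*\delta)>\zeta_c$.

Returning to the Anderson model, let $X_{z,k}=1$ if $H_{\Delta_z}$ has an eigenvalue with
\[
\varepsilon(E)\in[\delta(k+1),\delta(k+2)),
\]
and let $X_{z,k}=0$ otherwise. (The shift keeps the energies with $k\ge0$ strictly above $\mu$.) The vectors $X_z=(X_{z,k})_k$ are independent and identically distributed. By (K4), as $\ell\to\infty$, the law of $X_z$ converges to that of independent Bernoulli variables with parameter $p$.

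\subsection{The upper bound}
Fix $0<\zeta<\zeta'<\zeta''<\zeta_c$. Choose $\delta$ so small that $p<p_c(\GG_{\zeta''})$ and $\zeta'+C_*\delta<\zeta''$. Call two states a \emph{$\theta$-bond} if $\xi_{ij}\le\theta\ell$. The positions of states always refer to their centers.

\subsubsection{Clusters are small}
We work first with the states of $\Z^d$. Let $q_r(\theta)$ be the probability that a path of $\theta$-bonds leads from $B_r$ to the complement of $B_{10r}$.

If $M_1$ is large, the following two facts hold for all $r\ge r_0:=M_1\ell$, all $\theta\le\zeta''$ and large $\ell$. Both use the bound $O_{ij}\ge\e^{-\zeta''\ell}$, which holds for every $\theta$-bond.
\begin{enumerate}
\item[(i)] Except with probability $C\e^{-cr}$, no $\theta$-bond with an end in $B_{2000r}$ is longer than $r/10$. This follows from eq.\ \eqref{eq:moments} and Markov's inequality.
\item[(ii)] When Lemma \ref{lem:match} is applied at a scale at least $r$, the partners of a $\theta$-bond form a $(\theta+\e^{-cr})$-bond.
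\end{enumerate}

We claim that, for $\theta\le\zeta'$,
\begin{equation}\label{eq:recursion}
q_{100r}(\theta)\ \le\ C_1\,q_r(\theta+2\e^{-cr})^2+C\e^{-c\sqrt r},
\end{equation}
where $C_1$ depends only on $d$. (Recursions of this kind are used in \cite{Go}.) By (i), a path from $B_{100r}$ to the complement of $B_{1000r}$ visits $B_{r/2}(x)$ and $B_{r/2}(x')$, where $x,x'$ are points of a fixed grid of spacing $\lfloor r/2\rfloor$, with $|x|$ within $2r$ of $200r$ and $|x'|$ within $2r$ of $800r$. There are at most $C_1$ such pairs. A piece of the path leads from $B_{r/2}(x)$ to the complement of $B_{11r}(x)$ within $B_{12r}(x)$.

Pass to partners among the states of $B_{60r}(x)$. Except with probability $C\e^{-c\sqrt r}$, we obtain the following event: these states contain a path of $(\theta+\e^{-cr})$-bonds from $B_{3r/4}(x)$ to the complement of $B_{21r/2}(x)$ within $B_{13r}(x)$. The events for $x$ and $x'$ are independent. Passing back to partners in $\Z^d$ shows that each has probability at most $q_r(\theta+2\e^{-cr})+C\e^{-c\sqrt r}$. This proves eq.\ \eqref{eq:recursion}.

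To start the recursion, consider a path counted in $q_{r_0}(\zeta')$. By (i) we may stop it inside $B_{11r_0}$. Apply Lemma \ref{lem:local} with $M=13M_1$, and pass to partners in $B=B_{K\ell}$. Consecutive states $i,j$ of the new path have $\xi_{ij}\le(\zeta'+o(1))\ell$. In particular their rescaled energies are at most $\zeta'+o(1)$ in absolute value. By parts (a) and (c) and the triangle inequality for $\gamma$,
\[
O_{ij}\ \le\ |B|\,\e^{-2\gamma(x_i-x_j)+4\delta\ell}+2\e^{-c_0M\ell}.
\]
For large $M_1$ the last term is less than $O_{ij}/2$. Hence
\[
\Xi\big((x_i/\ell,\varepsilon(E_i)),(x_j/\ell,\varepsilon(E_j))\big)\ \le\ \zeta'+4\delta+o(1).
\]
By part (b), the path gives a path in $\GG_{\zeta''}$, of vertices with $X_v=1$, from $\{|z|\le3M_1/\delta\}$ to $\{|z|\ge8M_1/\delta\}$. As $\ell\to\infty$ the probability of such a path tends to its value for Bernoulli percolation with parameter $p$. That value tends to zero as $M_1\to\infty$, since subcritical site percolation on a quasi-transitive graph has cluster sizes with exponential tails \cite{AV}. So we can fix $M_1$ with $C_1q_{r_0}(\zeta')\le\frac14$ for all large $\ell$.

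Let $r_k=100^kr_0$ and $\theta_k=\zeta'-2\sum_{l<k}\e^{-cr_l}$. For large $\ell$ all $\theta_k$ exceed $\zeta$, and induction in eq.\ \eqref{eq:recursion} gives
\[
C_1q_{r_k}(\theta_k)\ \le\ \tfrac12\,2^{-2^k}.
\]
A \emph{cluster} is a connected component of the graph of $\zeta$-bonds. Let $D_x$ be the largest distance from $x$ of a state in the cluster of a state centered at $x$, with $D_x=0$ if $N_x=0$. We have shown that
\begin{equation}\label{eq:D}
\|D_x\|_q\ \le\ C_q\,\ell\qquad\text{for all }q<\infty .
\end{equation}

\subsubsection{A trial potential}
For a state $i$ of $\Z^d$, let $Y_i$ be the smallest first coordinate of a center in its cluster. Consider the stationary field
\[
W_x\ =\ \sum_{i:\,x_i=x}\ \sum_j\e^{-\xi_{ij}}(Y_i-Y_j)^2 .
\]
Only pairs in different clusters contribute, and for them $\e^{-\xi_{ij}}\le\min(\e^{-\zeta\ell},O_{ij})$. Also $|Y_i-Y_j|\le D_{x_i}+D_{x_j}+|x_i-x_j|$. By eqs.\ \eqref{eq:moments}, \eqref{eq:D} and Cauchy--Schwarz,
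\begin{equation}\label{eq:W}
\E W_0\ \le\ C\sum_y\min\big(\e^{-\zeta\ell},\e^{-c|y|}\big)(\ell+|y|)^2\ \le\ C\ell^{d+2}\e^{-\zeta\ell}.
\end{equation}

Now fix $\beta$ and let $r=L^{1/10}$. Call a state of $\Lambda_L$ \emph{interior} if $B_{4r}(x_i)\subset\Lambda_L$. By Borel--Cantelli, the following hold almost surely for all large $L$: each interior state has a partner $i'$ in $\Z^d$ as in Lemma \ref{lem:match}; $D_x\le r$ for $x\in\Lambda_L$; and $\Lambda_L$ is $r$-localized on itself.

Put $Y_i=Y_{i'}$ for interior states and $Y_i=x_i^{(1)}$ for the others, so that $|Y_i-x_i^{(1)}|\le2r$. In eq.\ \eqref{eq:CMA} take $\Phi_i=h(Y_i/L)$, where $h=0$ on $(-\infty,\frac13]$, $h=1$ on $[\frac23,\infty)$ and $h$ is linear in between. We use eq.\ \eqref{eq:cij} and distinguish three kinds of terms.
\begin{enumerate}
\item By localization, the lead terms and the pairs with $|x_i-x_j|>2r$ contribute $O(L^{2d}\e^{-cr})$.
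\item There are $O(L^{d-1}r)$ states that are not interior, since each has at least half its mass within $6r$ of the boundary. As $\sum_jO_{ij}=1$, the remaining pairs that involve such a state contribute $O(L^{d-3}r^3)=o(L^{d-2})$.
\item For interior pairs $|\e^{-\xi_{ij}}-\e^{-\xi_{i'j'}}|\le C\beta\e^{-cr}$. They contribute at most $CL^{-2}\sum_{x\in\Lambda_L}W_x+o(1)$.
\end{enumerate}
By the ergodic theorem, $\limsup_LL^{2-d}\mc C_L^{\MA}\le C\,\E W_0$ almost surely. Since $\zeta<\zeta_c$ was arbitrary, eq.\ \eqref{eq:W} proves eq.\ \eqref{eq:upper}.

\subsection{The lower bounds}
We treat the two bounds in eq.\ \eqref{eq:lower} together. Let $\GG=\GG_\zeta$ with $\zeta>\zeta_c$, or $\GG=\GG_\zeta^+$ with $\zeta>\zeta_c^+$. Let $\delta$ be small and, using eq.\ \eqref{eq:pc}, fix $p'\in(p_c(\GG),p)$. Choose $M\ge\zeta+3$ so large that $\Delta_{z'}\subset B_{M\ell/2}(bz)$ whenever vertices over $z$ and $z'$ are adjacent. Choose $K$ as in Lemma \ref{lem:local}, and so large that
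\begin{equation}\label{eq:K}
c_0K/2\ >\ M\max_{|y|\le1}\gamma(y)+2 .
\end{equation}
Call $z$ \emph{good} if the conclusions of Lemma \ref{lem:local}, translated by $bz$, hold. Call a vertex $v=(z,k)$ \emph{usable} if $z$ is good and $X_v=1$.

\subsubsection{Usable vertices percolate}
The good events are correlated with $X$, so we condition on all of $X$. The potentials in different cells then remain independent. Each good event depends on a number of cells that is bounded uniformly in $\ell$, and each value of $X_z$ has probability bounded below for large $\ell$. Therefore $\P(z\text{ is good}\mid X)\to1$ uniformly in $z$ and $X$.

A finitely dependent field with marginals close to one dominates a Bernoulli field with density close to one \cite{LSS}. So the usable vertices dominate the field $\chi_zX_{z,k}$, where $\chi$ is a Bernoulli field of density $1-o(1)$, independent of $X$. The vectors $\chi_zX_z$ are independent, and their law converges to the product law with parameter $p$. A non-trivial increasing event for one such vector has strictly larger probability at $p$ than at $p'$, and there are finitely many such events. Hence, for large $\ell$, the usable vertices dominate site percolation with parameter $p'$.

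Fix such an $\ell$. The $z$ with $B_{K\ell+1}(bz)\subset\Lambda_L$ form a cube of side $N\sim L/b$. Apply Proposition \ref{prop:cross} and Borel--Cantelli. Almost surely, for large $L$, there are $cN^{d-1}$ disjoint paths of usable vertices over this cube, whose end cells lie within $C\ell$ of the two leads. At least half of these paths have length at most $CN$.

\subsubsection{From local states to states of the sample}
Let $v=(z,k)$ be a usable vertex over the cube, and let $B=B_{K\ell}(bz)$. Lemma \ref{lem:local}(b) provides a state $\varphi_v$ of $B$, with center $x_v\in\Delta_z$ and energy $E_v$ within $\ell^{-4d}$ of the eigenvalue recorded by $X_v$. Part (c) applies to it.

This state need not be close to a single state of $\Lambda_L$, because resonances with distant regions do occur in a large sample. We therefore spread it over the states $\phi_i$ of $\Lambda_L$. Let $\partial B$ be the outer boundary of $B$, and put
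\[
\alpha_i=\langle\varphi_v,\phi_i\rangle,\qquad S_v=\Big\{i:\ \alpha_i^2>\frac{\|1_{\partial B}\phi_i\|^2}{2|\partial B|}\Big\}.
\]
Since $\sum_i\alpha_i^2=1$ and $\sum_i\|1_{\partial B}\phi_i\|^2=|\partial B|$, we have $\sum_{i\in S_v}\alpha_i^2\ge\frac12$. Let $P_v$ be the probability distribution on $S_v$ proportional to $\alpha_i^2$. Then $P_v(i)\le2\alpha_i^2$.

For any state $\varphi$ of $B$, with energy $E$,
\begin{equation}\label{eq:green}
(E_i-E)\langle\varphi,\phi_i\rangle\ =\ \sum_{u\in B,\ u'\in\partial B,\ u\sim u'}\varphi(u)\phi_i(u').
\end{equation}
Let $i\in S_v$, so that $|\phi_i(u')|\le\ell^C|\alpha_i|$. Taking $\varphi=\varphi_v$ gives $|E_i-E_v|\le\ell^C\e^{-c_0K\ell/4}$. By Lemma \ref{lem:local}(a), every other eigenvalue of $H_B$ is then at least $\frac12\ell^{-3d}$ from $E_i$. Expand $1_B\phi_i$ in the states of $B$ and use eq.\ \eqref{eq:green} again. For $y\in B_{M\ell}(x_v)$ this yields
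\[
|\phi_i(y)-\alpha_i\varphi_v(y)|\ \le\ 2\ell^{3d}\sum_{u\sim u'}Q_B(y,u)|\phi_i(u')|\ \le\ \ell^C\e^{-c_0K\ell/2}|\alpha_i| .
\]
By Lemma \ref{lem:local}(c) and eq.\ \eqref{eq:K}, the right side is at most $\frac12|\alpha_i\varphi_v(y)|$ for large $\ell$. Thus
\begin{equation}\label{eq:tail}
\phi_i(y)^2\ \ge\ \tfrac18P_v(i)\,\e^{-2\gamma(y-x_v)-2\delta\ell},\qquad y\in B_{M\ell}(x_v).
\end{equation}
This bound holds whatever the potential outside $B$ may be. Note also that $|\varepsilon(E_i)-\delta k|\le3\delta$ for $i\in S_v$, and that $E_i>\mu$ if $k\ge0$.

\subsubsection{Comparison of networks}
Write $c_{ij}=\sum_yc_{ij}(y)$, where $c_{ij}(y)$ is the contribution of the site $y$ to $O_{ij}$ in eq.\ \eqref{eq:rates}. Let $v,w$ be adjacent usable vertices, $i\in S_v$ and $j\in S_w$. By Lemma \ref{lem:local}(a) for the direct sum over cells, $\frac12\ell^{-3d}\le|E_i-E_j|\le\nu_0$. Apply eq.\ \eqref{eq:tail} to both states at $y=x_v$. The argument for eq.\ \eqref{eq:cij} gives, for large $\ell$,
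\[
c_{ij}(x_v)\ \ge\ P_v(i)P_w(j)\,\e^{-(\zeta+C_*\delta)\ell}.
\]
Given $\Phi$, put $\bar\Phi_v=\sum_iP_v(i)\Phi_i$. A given site equals $x_v$ for a bounded number of adjacent pairs $(v,w)$. So Jensen's inequality gives
\[
\sum_{\{i,j\}}c_{ij}(\Phi_i-\Phi_j)^2\ \ge\ c\,\e^{-(\zeta+C_*\delta)\ell}\sum_{\{v,w\}}(\bar\Phi_v-\bar\Phi_w)^2,
\]
where the last sum is over adjacent usable vertices.

Let $\mc V_a$ be the set of ends of our paths near lead $a$. By eq.\ \eqref{eq:tail} at $y=x_v$ and eq.\ \eqref{eq:contact}, $\sum_{v\in\mc V_a}P_v(i)\le\e^{C\ell}t_i^a$. Also $f_i(1-f_i)\ge\e^{-C\ell}$ for $i\in S_v$. Hence
\[
\sum_ic_i^a(\Phi_i-a)^2\ \ge\ \e^{-C\ell}\sum_{v\in\mc V_a}(\bar\Phi_v-a)^2 .
\]
When $\GG=\GG_\zeta^+$, only states above $\mu$ have been used. So the conductance in question is at least that of $cN^{d-1}$ parallel wires, each of resistance at most $CN\e^{(\zeta+C_*\delta)\ell}+2\e^{C\ell}$. After multiplication by $L^{2-d}$, the lower limit as $L\to\infty$ is at least
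\[
c\,b^{2-d}\,\e^{-(\zeta+C_*\delta)\ell}.
\]
Taking $\zeta$ close to the threshold and $\delta$ small proves eq.\ \eqref{eq:lower}. The proof of Theorem \ref{thm:main} is complete. \qed

\appendix
\section{Pauli exclusion}\label{app:excl}
Here we prove Proposition \ref{prop:excl}. Let $\pi$ be the product measure with $\pi(\eta_i=1)=f_i$, and let $\|\cdot\|$ be the norm of $L^2(\pi)$. For a function $F(\eta)$ put
\[
\nabla_iF=F|_{\eta_i=1}-F|_{\eta_i=0},\qquad\nabla_{ij}F=F|_{\eta_i=1,\eta_j=0}-F|_{\eta_i=0,\eta_j=1},
\]
and
\[
\mc D(F)=\sum_{\{i,j\}}c_{ij}\|\nabla_{ij}F\|^2+\sum_{i}\sum_{a=0,1}c_i^a\|\nabla_iF-a\|^2 .
\]

We first recall why
\begin{equation}\label{eq:var}
\sigma_L=\beta L^{2-d}\min_F\mc D(F).
\end{equation}
Let $\mu_0=\mu$ and $\mu_1=\mu+u/\beta$. The stationary measure has the form $(1+uF+O(u^2))\pi$. To first order, the net probability flux of a jump from $i$ to $j$ is $uc_{ij}\nabla_{ij}F$, and that of an injection into $i$ from lead $a$ is $uc_i^a(a-\nabla_iF)$. In each case the flux is multiplied by the $\pi$-weight of the other occupation numbers. Stationarity is therefore the Euler--Lagrange equation for $\mc D$. Testing that equation against $F$ gives
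\[
\mc D(F)=\sum_ic_i^1\int(1-\nabla_iF)\,\di\pi=\frac{\di\mc J}{\di u}\Big|_{u=0},
\]
which is eq.\ \eqref{eq:var}. The trial functions $F=\sum_i\Phi_i\eta_i$ now show that $\sigma_L\le\sigma_L^{\MA}$.

The lower bound rests on the following lemma.

\begin{lem}\label{lem:path}
Let $1,\dots,N$ label distinct states with energies at least $\mu$. Put $g_0=\nabla_1F$, $g_k=\nabla_{k,k+1}F$ for $0<k<N$, and $g_N=\nabla_NF-1$. Then $9\sum_{k=0}^N\|g_k\|\ge1$.
\end{lem}

\begin{proof}
Regard the leads as the positions $0$ and $N+1$. Given $\eta$, let $y_1<\dots<y_l$ be the occupied positions in $\{1,\dots,N\}$, and put $y_0=0$, $y_{l+1}=N+1$. For $j=l,l-1,\dots,0$, in this order, move a particle from $y_j$ to $y_{j+1}$ in unit steps. Every move respects exclusion, each step $k\to k+1$ is made exactly once, and at the end $\eta$ is restored. The increments of $F$ sum to zero, so
\[
1\ \le\ \sum_{k=0}^N|g_k(\eta^{(k)})| .
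\]
Here $\eta^{(k)}$ is the configuration of the particles at rest during the step $k\to k+1$. It is obtained from $\eta$ by deleting the last particle in $[1,k]$ and the first in $[k+1,N]$, when they exist.

Let $z_y=f_y/(1-f_y)\le1$. For a configuration $\eta'$, let $S_-$ be the sum of $z_y$ over the run of empty positions $k,k-1,\dots$, and let $S_+$ be the sum over the run $k+1,k+2,\dots$, both within $[1,N]$. Summing over the possible deleted particles gives
\[
\pi(\eta^{(k)}=\eta')\ \le\ \pi(\eta')(1+S_-)(1+S_+).
\]
Under $\pi$ the variables $S_\pm$ are independent. Position $y$ is empty with probability $(1+z_y)^{-1}\le2^{-z_y}$, so $\pi(S_\pm>t)\le2^{-t}$. Thus
\[
\|1+S_\pm\|^2\le1+2/\log2+2/(\log2)^2<9 .
\]
By Cauchy--Schwarz, $\int|g_k(\eta^{(k)})|\,\di\pi\le9\|g_k\|$.
\end{proof}

Given $F$, consider the complete graph on lead $0$ and the states with $E_i\ge\mu$. Give the edge $\{i,j\}$ the length $9\|\nabla_{ij}F\|$, and give the edge from the lead to $i$ the length $9\|\nabla_iF\|$. Let $\Phi_i$ be the distance from the lead to $i$, truncated at $1$. Then
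\[
|\Phi_i-\Phi_j|\le9\|\nabla_{ij}F\|,\qquad\Phi_i\le9\|\nabla_iF\|,\qquad1-\Phi_i\le9\|\nabla_iF-1\|,
\]
where the last inequality is Lemma \ref{lem:path} for a shortest path. Hence $\mc C_L^+\le81\,\mc D(F)$, and eq.\ \eqref{eq:var} completes the proof. \qed

\section{Disjoint crossings}\label{app:cross}
Let $\GG$ be one of the graphs of \S\ref{sec:lattice}, and let $R$ bound the length of its edges in $z$. We identify a subset of $\Z^d$ with the set of vertices over it.

\begin{prop}\label{prop:cross}
Consider site percolation on $\GG$ with parameter $p'\in(p_c(\GG),1)$. For large $N$, with probability at least $1-\e^{-cN^{d-1}}$, the box $[1,N]^d$ contains $cN^{d-1}$ disjoint open paths from $\{z^{(1)}\le C\}$ to $\{z^{(1)}\ge N-C\}$.
\end{prop}

Results of this kind go back to Grimmett and Marstrand \cite{GM}; for marked Poisson models see \cite{FH}. We include a proof for our graphs. It follows the form of the argument that avoids seeds, as in \cite{MT,DKT}.

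\begin{proof}
Fix $p_c<p_1<p_2<p'$ and $0<\epsilon\le p_1$ with $p_1+100\epsilon\le p_2$. Let $\theta=\log(1-\epsilon)/\log(1-p_1)\in(0,1]$, and let $\eta>0$ be small.

\emph{Step 1: reaching a prescribed face.} A \emph{facet} of $B_J$ is an image of $\{J\}\times[0,J]^{d-1}$ under a reflection or permutation of coordinates, or a composition of these. There are $d2^d$ facets. We claim that there are $k_0$ and $J$ with the following property. For every facet and every set $S\subset B_{R(k_0+1)}$ of at least $k_0$ vertices, with probability at least $1-\eta$ a $p_1$-open path in $B_J$ leads from $S$ to within distance $R$ of the facet.

Each vertex lies in an infinite cluster with probability bounded below, and these events decorrelate at large distance. By Chebyshev's inequality we can choose $k_0$ so that any $k_0$ vertices meet an infinite cluster with probability at least $1-\eta/3$. Choose $k\ge R(k_0+1)$ so that $B_k$ meets an infinite cluster with probability at least $1-(\eta/3)^{d2^d}$. By the Harris inequality and symmetry, for each $J>k$ and each facet, $B_k$ is joined within $B_J$ to the $R$-neighborhood of the facet with probability at least $1-\eta/3$. Finally, the infinite cluster is unique \cite{BK}. So for large $J$, with probability at least $1-\eta/3$, all vertices of $B_k$ that are joined to distance $J-R$ from the origin are joined to each other within $B_J$. The claim follows.

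\emph{Step 2: crossing a slab.} Consider coarse sites $\mathsf x\in\{0,\dots,l\}^2\times\{0\}^{d-2}$, and let $U=\bigcup_{\mathsf x}B_{2J}(J\mathsf x)$. To each oriented coarse edge $(\mathsf x,\mathsf x')$ attach an independent percolation of density $\epsilon$ on $B_{2J}(J\mathsf x)$, called its \emph{sprinkle}. Each vertex is covered by at most $100$ sprinkles. So their union with the $p_1$-configuration is dominated by percolation with parameter $p_2$.

We grow a connected set $\mc X\subset U$, with outer boundary $\partial\mc X$ in $U$. Start from $U\cap\{z^{(1)}\le0\}$. At the start, and after every later addition, we add all $p_1$-open clusters of $U$ adjacent to the current set. The $p_1$-configuration outside $\mc X\cup\partial\mc X$ is never examined. Certain coarse sites are \emph{reached}, and each of these has an \emph{anchor} $z\in B_J(J\mathsf x)$ within distance $R$ of $\mc X$. Initially the left column is reached, with anchors $J\mathsf x$.

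As long as possible, test an untested edge from a reached site $\mathsf x$, with anchor $z$, to an unreached site $\mathsf x'$. Choose a facet of $B_J(z)$ that lies in $B_J(J\mathsf x')$. One exists: take the face in the direction of $\mathsf x'-\mathsf x$, and let each of the other coordinates move toward that of $J\mathsf x$. Let $F$ be the $R$-neighborhood of this facet in $B_J(z)$. Add to $\mc X$ the vertices of $\partial\mc X$ that belong to the sprinkle of the edge, followed by the adjacent $p_1$-clusters. The test succeeds if $\mc X$ now meets $F$. In that case $\mathsf x'$ is reached, with a suitable point of the facet as its anchor.

We bound the conditional probability of failure. We may suppose that $\mc X\cap F=\emptyset$ before the test. Let $Z$ count the vertices of $\partial\mc X\cap B_J(z)$ that lie in $F$ or are adjacent to a $p_1$-open path to $F$ in $B_J(z)\setminus(\mc X\cup\partial\mc X)$. Resample the $p_1$-configuration on $\mc X\cup\partial\mc X$, so that it is again a product field. If the $Z$ vertices are all closed, no open path in $B_J(z)$ leads from $\mc X$ to $F$. Being connected, $\mc X$ has at least $k_0$ vertices in $B_{R(k_0+1)}(z)$. So Step 1 gives $\E(1-p_1)^Z\le\eta$. The test succeeds if the sprinkle contains one of the $Z$ vertices. By Jensen's inequality it fails with conditional probability at most
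\[
\E(1-\epsilon)^Z\ \le\ \eta^\theta .
\]

If the right column is never reached, some dual path from top to bottom crosses only edges whose tests failed. For small $\eta$ this has probability at most $l\sum_{j>l}(3\eta^\theta)^j\le\e^{-l}$. If the right column is reached, $\mc X$ contains an open path from $\{z^{(1)}\le R\}$ to $\{z^{(1)}\ge(l-1)J-R\}$.

\emph{Step 3: many crossings.} Take $l=\lfloor N/J\rfloor-5$. The box $[1,N]^d$ contains $cN^{d-2}$ disjoint translates of $U$. So at parameter $p_2$ there is no crossing with probability at most $\e^{-cN^{d-1}}$. If at parameter $p'$ there are at most $j$ disjoint crossings, then by Menger's theorem some $j$ or fewer open vertices meet every crossing. Thinning from $p'$ to $p_2$ closes all of them with probability at least $(1-p_2/p')^j$, as in \cite{ACCFR}. Hence
\[
\P_{p'}(\text{at most }j\text{ disjoint crossings})\ \le\ (1-p_2/p')^{-j}\,\e^{-cN^{d-1}}.
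\]
Take $j$ to be a small multiple of $N^{d-1}$.
\end{proof}

\end{document}
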